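# Kähler–Einstein submanifolds of complex projective space have positive Einstein constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Kähler–Einstein metric induced by a local holomorphic immersion into a finite-dimensional complex projective space has positive Einstein constant. There is no assumption on dimension, codimension, compactness or symmetry. Consequently every Einstein germ of complex submanifold of projective space is algebraic and extends to a Fano manifold. The main tool is a theorem on holomorphic foliations with Zariski dense leaves: transversality to such a foliation survives certain degenerations of subvarieties.

## 1. Introduction

Give $\mathbb P^N$, $N<\infty$, the Fubini–Study form $i\partial\bar\partial\log|Z|^2$. Let $M\subset\mathbb P^N$ be a connected complex submanifold of dimension $n\ge1$, not necessarily closed, whose induced metric satisfies $\operatorname{Ric}(\omega)=\lambda\omega$. Must $\lambda$ be positive? This is the problem motivating the paper of Arezzo, Li and Loi [ALL, Problem 1.4].

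The following was known.

* The answer is yes for constant holomorphic sectional curvature (Calabi [C]) and in codimension at most two (Smyth [Sm], Chern [Ch], Tsukada [T]).
* The answer is yes if $M$ is compact (Hulin [H2]).
* The case $\lambda=0$ does not occur (Arezzo–Li–Loi [ALL], together with [H1, H2]).
* The answer is yes if $M$ has a nonzero local holomorphic Killing field (Salis [Sa], November 2026).

The general case $\lambda<0$ remained open; see [Sa]. We settle it.

**Theorem 1.1.** *If the induced metric of $M\subset\mathbb P^N$ satisfies $\operatorname{Ric}(\omega)=\lambda\omega$, then $\lambda>0$. Consequently $M$ is an open subset of a smooth projective Fano subvariety of $\mathbb P^N$ whose induced metric is Einstein.*

We use two results of Hulin [H1]. First, $\lambda$ is rational (see also [LM]). Second, $M$ extends to a complete, injectively immersed Einstein submanifold. The second result and the theorems of Myers and Chow give the last sentence of Theorem 1.1 once $\lambda>0$ is known.

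Every classification of compact Einstein submanifolds therefore becomes a local classification. For example, Caibăr and Loi [CL] proved that the compact examples of dimension two are those in the following statement.

**Corollary 1.2.** *Every Einstein germ of complex surface in $\mathbb P^N$ is unitarily congruent to a piece of a standard Veronese embedding of $\mathbb P^2$, or of a standard $(m,m)$ Segre–Veronese embedding of $\mathbb P^1\times\mathbb P^1$.*

Likewise, the homogeneity conjecture [LZ, Conjecture 4.2] is reduced to its compact case, which we do not settle.

**Method.** Hulin's proof in the compact case shows that, if $\lambda\le0$, Bochner coordinates map $M$ onto almost all of $\mathbb C^n$ while having image of finite volume. A noncompact $M$ is a transcendental leaf of a foliation, and neither statement is available for it.

We show instead that Bochner coordinates already produce infinite volume on a single foliated chart. To find that chart, we let a fibre of the Bochner map tend to infinity and prove that some component of its limit is transverse to the foliation. The transversality theorem is stated in §3, applied in §4, and proved in §§5–7.

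## 2. The foliation

Call a regular holomorphic foliation on a connected projective manifold *minimal* if no nonempty proper algebraic subset is a union of leaves.

Assume $\lambda\le0$ and put $\kappa=n+1-\lambda>0$. If $f(w)\in\mathbb C^{N+1}$ is a lifted local parametrization of an $n$-dimensional submanifold, put
$$\hat f=f\wedge\partial_1f\wedge\dots\wedge\partial_nf,\qquad u_f=|\hat f|/|f|^{\kappa}>0 .$$

**Proposition 2.1.** *There is a smooth projective variety $Y\subset\mathbb P^N$ with a minimal foliation $\mathcal F$ of rank $n$ having the following property. If $e$ and $f$ are lifted local parametrizations of any two leaves and $P(z,w)=\langle f(w),e(\bar z)\rangle$, then*
$$\big|\det(\partial_{z_i}\partial_{w_j}\log P)\big|=u_e(\bar z)\,u_f(w)\,|P|^{-\lambda}\qquad\text{where }P\ne0.\tag{1}$$

*Proof.* For any two parametrizations, the Schur complement formula gives
$$\det(\partial_{z_i}\partial_{w_j}\log P)=P^{-n-1}\langle\hat f(w),\hat e(\bar z)\rangle.\tag{2}$$
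So the Einstein equation on $M$ says locally that $|\hat f/h|=|f|^\kappa$ for a nowhere zero holomorphic function $h$.

Write $\kappa=a/b$ with positive integers $a,b$. By Calabi's rigidity theorem [C], $(\hat f/h)^{\otimes b}=\Psi(f^{\otimes a})$ for a linear isometry $\Psi$ defined on the span of the vectors $f^{\otimes a}$. Let $Y_1$ be the Zariski closure of $M$. This identity extends the Gauss map of $M$ to a morphism $\gamma:Y_1\to\operatorname{Gr}(n+1,N+1)$. For unit representatives we have
$$|\langle\gamma(y),\gamma(y')\rangle|=|\langle y,y'\rangle|^\kappa.\tag{3}$$

By Zariski density, $y\subset\gamma(y)$ everywhere. Hence $\mathcal F_y=\operatorname{Hom}(y,\gamma(y)/y)$ defines a subbundle of $T\mathbb P^N|_{Y_1}$. It is tangent to $Y_1$ and closed under brackets, because these algebraic conditions hold along $M$.

Choose a minimal nonempty $\mathcal F$-invariant algebraic subset $Y\subset Y_1$. The irreducible components and the singular locus of an invariant set are invariant [Se]. So $Y$ is smooth and irreducible, and $\mathcal F|_Y$ is a minimal foliation. The Gauss map of each leaf is $\gamma$, so (2) and (3) give (1). ∎

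## 3. Degenerations

Let $(Y,\mathcal F)$ be any minimal foliation, of rank $n$ and codimension $q$. Fix a countable algebraically closed field $k\subset\mathbb C$ over which it is defined. Put
$$K=\overline{k(Y)},\qquad\Omega=\Omega_{K/k}.$$
Let $W\subset\Omega$ be the $q$-dimensional space of forms vanishing on $\mathcal F$. For a subfield $k\subset L\subset K$, let $dL$ denote the $K$-span of the differentials of its elements.

A *model* is a smooth projective $k$-variety $X$, with $k(Y)\subset k(X)\subset K$, such that $X\to Y$ is a morphism. Models form a countable directed system. We pass to larger models whenever convenient.

Let $C\supset k$ be algebraically closed. An irreducible subvariety of $X_C$ is *generic* if it lies in no proper $k$-subvariety of $X$. A *generic subvariety $Q$ over $C$* means a compatible system of such subvarieties $Q_X$, one for each model. A generic subvariety of one model extends to such a system.

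The algebraic closure $K_Q$ of the function fields of the $Q_X$ contains $K$. For a space $S$ of forms, let $S|_Q$ be the span of its image in $\Omega_{K_Q/C}$, and put
$$\operatorname{rk}_QS=\dim S|_Q.$$
Thus $Q$ is generically transverse to $\mathcal F$ exactly when $\operatorname{rk}_QW=q$.

Let $\Lambda$ be the field of convergent Puiseux series in $t$. A *degeneration* is a generic subvariety $Q$ over $\Lambda$. On each model, after a ramified base change, it defines a flat family over a disc. The special fibre has pure dimension $\dim Q$.

We call $Q$ *admissible* if, on every model, every component of the special fibre is generic. A *limit* $Q^0$ of $Q$ is a compatible system of these components, and is a generic subvariety over $\mathbb C$. By properness, special fibres on larger models map onto those on smaller ones. So each component on each model belongs to a limit.

**Theorem 3.1.** *If $Q$ is an admissible degeneration with $\operatorname{rk}_QW=q$, then some limit $Q^0$ has $\operatorname{rk}_{Q^0}W=q$.*

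The following operation will be used for induction.

**Lemma 3.2 (slicing).** *Let $Q$ be admissible. Let $\pi:X\to Z$ be a surjective $k$-morphism from a model to a projective variety, and put $\Pi=d(k(Z))$. Let $R=\pi(Q_X)$ have dimension $e$, and let $R^0$ be a component of its special fibre.*

*Then there is an admissible $Q'$ of dimension $\dim Q-e$ such that, for all $S\subset\Omega$,*
$$\operatorname{rk}_{Q'}S=\operatorname{rk}_Q(S+\Pi)-e.$$
*Moreover, each limit $Q'^0$ lies in a limit $Q^0$ such that $\pi(Q^0_X)=R^0$ and, for all $S$,*
$$\operatorname{rk}_{Q'^0}S=\operatorname{rk}_{Q^0}(S+\Pi)-e.$$

*Proof.* Choose a very general $r_0\in R^0(\mathbb C)$ and a point $r\in R(\Lambda)$ specializing to it. Proper subvarieties of $R$ have special fibres of dimension less than $e$. So we can arrange that $r$ avoids any prescribed countable family of them.

Let $Q'$ be a compatible system of components of the fibres of $Q$ over $r$. It is generic, and the first formula follows from generic smoothness.

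On each model above $X$, the special fibre of $Q'$ has pure dimension $\dim Q-e$ and lies over $r_0$. Each of its components is therefore a component of a very general fibre of $D\to R^0$, for a unique component $D$ of the special fibre of $Q$. This gives admissibility and the second formula. Only countably many conditions on $r_0$ are involved, since there are countably many models and subspaces $S$. ∎

## 4. Proof of Theorem 1.1 from Theorem 3.1

Assume $\lambda\le0$ and take $(Y,\mathcal F)$ from Proposition 2.1. Fix a lifted parametrization $e$ of a piece of a leaf by a ball $\mathbb B\subset\mathbb C^n$ centred at $0$. Using local lifts of $y\in Y$, put
$$P(z,y)=\langle y,e(\bar z)\rangle,\qquad \xi(z,y)=(\partial_{z_i}\log P)_{i=1}^n\in\mathbb C^n\subset\mathbb P^n.$$
The meromorphic map $\xi$ does not depend on the lifts.

For a model $X$, let $\Gamma_X\subset\mathbb B\times X\times\mathbb P^n$ be the closure of the graph of $\xi$. It has dimension $2n+q$. Its part $\Gamma_X^\infty$ over the hyperplane at infinity $H_\infty$ has pure codimension one.

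**Lemma 4.1.** *No component of $\Gamma^\infty_X$ projects into a proper algebraic subset of $X$.*

*Proof.* Suppose one does. Work on the normalization of $\Gamma_X$, near a general point of a divisor $D=\{s=0\}$ over this component. There $D\to\mathbb B\times X\times H_\infty$ is an immersion. The fibres of the projection to $X$ define a foliation of rank $n$, which extends regularly across a general point of $D$. Let $v$ be a holomorphic vector field tangent to it.

Some nonzero local function on $X$ pulls back to $s^b$ times a unit, with $b>0$. Since $v$ kills this function, $v(s)/s$ is holomorphic. In particular, $D$ is a union of leaves. Also $P$ is a power of $s$ times a unit, so
$$\sum_i\xi_i\,v(z_i)=v(\log P)$$
is holomorphic. Since $\xi$ tends to infinity along $D$, we get $\sum a_iv(z_i)=0$ on $D$, where $[a]$ is the coordinate on $H_\infty$.

A leaf in $D$ maps to a point of $X$. It therefore immerses into $\mathbb B\times H_\infty$ as an $n$-dimensional integral manifold of the contact structure $\sum a_i\,dz_i=0$. But such integral manifolds have dimension at most $n-1$. ∎

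The manifold $\mathbb B\times H_\infty$ has dimension $2n-1$. By Lemma 4.1, Sard's theorem and countability, we can fix a point $(z,[a])$ in it such that, for every model $X$:

> (∗) The fibre of $\Gamma_X^\infty$ over $(z,[a])$ has dimension at most $q$, and meets each proper $k$-subvariety of $X$ in dimension less than $q$.

By (1), the rational map $\xi_z=\xi(z,\cdot):Y\dashrightarrow\mathbb C^n$ is a local biholomorphism on leaves wherever $P\neq0$. Choose a very general $b\in\mathbb C^n$. Let $Q$ be the closure of a component of the fibre of $\xi_z$ over $a/t+b\in\Lambda^n$, extended to all models.

Then $Q$ is a degeneration of dimension $q$ with $\operatorname{rk}_QW=q$. Its special fibres lie in the fibres described in (∗), so it is admissible. By Theorem 3.1, some component $Q^0_Y$ of its special fibre is generically transverse to $\mathcal F$.

Take a general point $y\in Q^0_Y$. Choose a relatively compact foliated chart $O\ni y$ with coordinates $(w,\tau)\in\mathbb C^n\times\mathbb C^q$, where $\tau$ is constant on plaques. Let $G\subset Y\times\mathbb P^n$ be the closure of the graph of $\xi_z$.

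By (∗), the fibre of $G$ over $[a]$ coincides with $Q^0_Y$ near $y$. By transversality, $(y,[a])$ is isolated in its fibre under
$$(\xi,\tau):G\cap(O\times\mathbb P^n)\longrightarrow\mathbb P^n\times\mathbb C^q.$$
Both spaces have pure dimension $n+q$. Hence the image contains a neighbourhood of $([a],\tau(y))$.

The part of $G$ over $\{P=0\}$ has image of measure zero. Since $[a]$ lies at infinity, the image of $O\setminus\{P=0\}$ under $(\xi_z,\tau)$ has infinite Euclidean volume in $\mathbb C^n\times\mathbb C^q$.

On the other hand, the Jacobian of this map is $\det(\partial\xi_i/\partial w_j)$. By (1) it is bounded on $O\setminus\{P=0\}$, because $\lambda\le0$. So the image has finite volume, a contradiction. ∎

The rest of the paper proves Theorem 3.1.

## 5. Flat subspaces and closed fields

A subspace of $W$ is *flat* if it is stable under Lie derivatives along $\mathcal F$, that is, under the Bott connection. Flat subspaces are closed under sums and intersections, and the Jordan–Hölder theorem applies to them. A *factor* of a flat subspace is an isomorphism class of simple subquotients, with their connections.

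**Lemma 5.1.** *On a finite étale cover of $Y$, a given flat subspace extends to a subbundle of the conormal bundle of $\mathcal F$. Likewise, an isomorphism of flat subquotients extends to an isomorphism of bundles.*

*Proof.* The subspace defines an irreducible subvariety $Z$ of a Grassmann bundle, generically finite over $Y$. It is invariant under the Bott connection. Over a foliated chart, $Z$ is therefore a product with the plaque.

The locus over which $Z\to Y$ is not étale is thus a proper invariant algebraic subset, and so is empty. The induced foliation on $Z$ is again minimal.

For an isomorphism, apply the same argument to its graph. The locus where the resulting subbundle is not the graph of an isomorphism is invariant, hence empty. ∎

We recall the standard quotient by chains of fibres; compare Campana [Cam].

**Lemma 5.2.** *Let $\pi_i:X\dashrightarrow Z_i$, $0\le i\le s$, be dominant maps with irreducible general fibres, and suppose $k(Z_0)=\bigcap_{i\ge1}k(Z_i)$. Consider chains of points in which consecutive points lie in a common fibre of $\pi_1,\dots,\pi_s,\pi_1,\dots$ in turn. Then the endpoints of sufficiently long general chains starting at a general point $x$ are dense in the fibre of $\pi_0$ through $x$.*

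*Proof.* General chains of a fixed length form an irreducible variety. The closures of their pairs of endpoints form an increasing sequence of irreducible subvarieties of $X\times X$. This sequence stabilizes at some $\Gamma$.

Adding a step at either end does not enlarge $\Gamma$. Hence the rational map $x\mapsto\Gamma_x$ to the Chow variety is constant on general fibres of each $\pi_i$, $i\ge1$. It therefore factors through $\pi_0$. Since $x\in\Gamma_x$, the claim follows. ∎

A general chain stays in one leaf of any foliation tangent to the fibres used. So, for algebraically closed subfields $L_1,L_2$ of an algebraically closed field of finite transcendence degree over $k$,
$$A\subset dL_1\cap dL_2,\quad A\text{ integrable}\quad\Longrightarrow\quad A\subset d(L_1\cap L_2).\tag{4}$$

We also use the following fact, which follows by differentiating a reduced echelon basis.

> (†) A subspace of $K^m$ stable under a set of derivations, acting coordinatewise, is defined over their field of constants.

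Call a subfield $L\subset K$ *closed* if
$$L=\{f\in K:df\in W+dL\},$$
and put $W_L=W\cap dL$. Closed fields are algebraically closed, and $K$ itself is closed.

**Lemma 5.3.** *If $L$ is closed, then $W_L$ is integrable and flat. Every flat subspace of $W_L$ is spanned by elements of $\Omega_{L/k}$.*

*Proof.* The derivations annihilating $W+dL$ have field of constants $L$. Their Lie derivatives act coordinatewise on $dL=K\otimes_L\Omega_{L/k}$. They preserve $W_L$ and every flat subspace of it. By (†), all these spaces are defined over $L$.

If $\theta\in W_L\cap\Omega_{L/k}$, then $d\theta$ lies in $\bigwedge^2dL$ and vanishes on $\mathcal F$. Thus $d\theta\in W_L\wedge dL$. This proves integrability, which implies flatness. ∎

Lemma 5.3 used only the integrability of $W$, so it also holds in field extensions. The next lemma, in the spirit of Ax [Ax], says that failure of transversality always has an algebraic cause.

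**Lemma 5.4.** *Let $Q$ be a generic subvariety over $\mathbb C$. If $\operatorname{rk}_QdL\ge\dim W_L$ for every closed $L$, then $\operatorname{rk}_QW=q$.*

*Proof.* Regard $Q$ as defined over an algebraically closed field $C$ of finite transcendence degree over $k$. Work in $\Omega_{K_Q/k}$, taking spans over $K_Q$. Put
$$I=\{g\in K_Q:dg\in W+dC\},\qquad A=W\cap dI,\qquad L=K\cap I.$$
Then $W+dI=W+dC$. So $I$ is closed in $K_Q$, and $L$ is closed in $K$. Counting dimensions gives
$$\dim A=\operatorname{trdeg}(I/C)+q-\operatorname{rk}_QW.$$

By Lemma 5.3, $A$ is integrable. It lies in $dK\cap dI$, so (4) gives $A\subset dL$. Therefore
$$\dim A\le\dim W_L\le\operatorname{rk}_QdL\le\operatorname{trdeg}(I/C),$$
which forces $\operatorname{rk}_QW=q$. ∎

For each factor $U$ of $W$, define
$$L_U=\bigcap\{L:\ L\text{ is closed and }U\text{ is a factor of }W_L\}.$$

If $L\subset K$ is algebraically closed, every sufficiently large model has a morphism $X\to T$ with $k(T)=L\cap k(X)$. Its geometric generic fibre $F=X\times_T\operatorname{Spec}L$ is a smooth connected projective $L$-variety. We call it the *$L$-fibre* of $X$.

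**Lemma 5.5.** *If $L\supset L_U$, then the bundle $U$ is trivial on the $L$-fibre of every sufficiently large model.*

*Proof.* It suffices to treat $L=L_U$. Since transcendence degrees are finite, we can write $L_U=L_1\cap\dots\cap L_s$, where each $L_i$ is closed and $U$ is a factor of $W_{L_i}$. Take a model $X$ with corresponding morphisms $\pi_i:X\to Z_i$, and let $\pi_0$ correspond to $L_U$.

By Lemma 5.3, we may assume that $W_{L_i}$, and two flat subspaces of it with quotient $U$, have bases of rational forms on $Z_i$. These bases define rational transport isomorphisms $U_x\to U_{x'}$ between general points of the same fibre of $\pi_i$.

We claim that these transports are uniformly bounded for a Hermitian metric on $U$. It is enough to prove this for $W_{L_i}$. By Lemmas 5.1 and 5.3 and the Frobenius theorem, this bundle has a frame $d\tau_1,\dots,d\tau_r$ near every point, pulled back from an étale cover of $Y$. Cover $X$ by finitely many semialgebraic open sets $O_\alpha$, each relatively compact in the domain of such a frame.

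Near a general fibre of $\pi_i$, the functions $\tau_j$ locally factor through $\pi_i$. On each connected component of the intersection of this fibre with $O_\alpha$, transport is therefore the identity in the frame $d\tau$.

The number of these components is bounded independently of the fibre, as in any semialgebraic family. The fibre is connected and the transition matrices between the frames are bounded. This proves the claim. Exchanging $x$ and $x'$ bounds the inverses too.

Now compose transports along the chains of Lemma 5.2, starting at a fixed very general point $x$. On a smooth projective model of the variety of these chains, we obtain a rational trivialization of the pullback of $U$ by the endpoint map. It and its inverse are bounded, so it is a holomorphic trivialization.

Cutting by hyperplanes shows that $U$ is trivial on a generically finite cover of the fibre of $\pi_0$ through $x$. This fibre is a base change to $\mathbb C$ of the $L_U$-fibre. By specialization, such a cover exists over $L_U$. The $L_U$-fibres of sufficiently large models dominate it. ∎

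## 6. Holomorphic one-forms

A vector bundle is *unipotent* if it is an iterated extension of trivial bundles.

**Lemma 6.1.** *Let $F$ be a smooth connected complex projective variety, $y\in F$, and $\theta:E\to\Omega_F^1$ a morphism from a unipotent bundle. There is a linear map $h:E_y\to H^0(F,\Omega^1_F)$ such that, for every unipotent subbundle $A\subset E$, the forms $h(A_y)$ span $\theta(A)$ at the generic point.*

*Proof.* First, $E$ has a smooth frame with
$$\bar\partial e_j=\sum_{i<j}\alpha_{ij}e_i,\qquad\partial\alpha_{ij}=0.$$
Indeed, start with any smooth frame adapted to the filtration by trivial line bundles. Proceed by increasing $j$ and, for fixed $j$, by decreasing $i$. The equation $\bar\partial^2=0$ and the previous steps show that $\partial\alpha_{ij}$ is closed. By the $\partial\bar\partial$-lemma, adding a smooth multiple of $e_i$ to $e_j$ makes it zero.

In such a frame, every holomorphic section has constant coefficients, since by descending induction they are pluriharmonic. Applying this to Hom bundles shows that morphisms between unipotent bundles have constant matrices.

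Put $\theta_j=\theta(e_j)$, so that $\bar\partial\theta_j=\sum_{i<j}\alpha_{ij}\wedge\theta_i$. Inductively, $\partial\theta_j$ is holomorphic and $\partial$-exact, hence zero. Write $\theta_j=h_j+\partial u_j$ with $h_j$ holomorphic, and set $h(e_j(y))=h_j$.

Suppose inductively that $h_1,\dots,h_{j-1}$ and $\theta_1,\dots,\theta_{j-1}$ have the same span on a dense open set. Let $\gamma$ be a nonzero wedge product of as many of these $h_i$ as possible. Then $\gamma\wedge\theta_i=0$ for $i<j$. So $\gamma\wedge\partial u_j$ is holomorphic and $\partial$-exact, hence zero. Thus the spans also agree at step $j$.

This proves the assertion for $E$. It follows for $A$ by applying the same argument to $A$, since the inclusion has a constant matrix. ∎

For the rest of this section, $Q$ is an admissible degeneration,
$$L=\{f\in K:df|_Q=0\},$$
and $F$ is the $L$-fibre of a large model $X\to T$. Each member $Q_{X,t}$ of the family lies in a single fibre $X_{b(t)}$. Hence forms in $\Omega_{K/L}$, in particular those in $H^0(F,\Omega^1_F)$, can be restricted to $Q$ and to its limits.

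**Lemma 6.2.** *Let $V\subset H^0(F,\Omega_F^1)$ be an $L$-subspace with $\operatorname{rk}_QV=\dim V$. Then some limit has $\operatorname{rk}_{Q^0}V=\dim V$.*

*Proof.* Let $p=\dim V$ and $d=\dim Q$. Enlarge $X$ so that a basis of $V$ is defined over $k(T)$. Its wedge product gives a holomorphic $p$-form $\gamma_b$ on each general fibre $X_b$.

By admissibility, $b_0=b(0)$ is generic over $k$. So near $b_0$ the forms are defined and the family is smooth and topologically trivial. The special cycle of $Q_X$ and the nearby cycles $Q_{X,t}$ have the same class $\alpha$ in the homology of the fibres. For a Kähler form $\omega_X$, put
$$\Phi(b)=\int_\alpha i^{p^2}\gamma_b\wedge\bar\gamma_b\wedge\omega_X^{d-p}.$$
Then $\Phi(b(t))>0$ for small $t\ne0$.

Suppose $\gamma_{b_0}$ vanishes on every component of the special cycle. Spread this cycle out over a $k$-variety whose function field is a field of definition containing $k(b_0)$. This variety maps submersively to $T$ at the given generic point. So every fibre near $X_{b_0}$ contains a cycle of class $\alpha$ on which $\gamma_b$ vanishes. Then $\Phi=0$ near $b_0$, a contradiction. ∎

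The next lemma is a form of Ax's argument for abelian varieties.

**Lemma 6.3.** *Let $H\subset H^0(F,\Omega^1_F)$ be an $L$-subspace. Put*
$$I=\{g\in K_Q:dg\in H|_Q\},\qquad e=\operatorname{trdeg}(I/\Lambda).$$
*There are a field $L\subset L'\subset K$ and a subspace $H'\subset H\cap\Omega_{L'/L}$ such that*
$$\operatorname{rk}_QdL'=e,\qquad H'|_Q=dL'|_Q,\qquad\dim(H/H')=\operatorname{rk}_QH-e.$$

*Proof.* The inclusion $K\subset K_Q$ gives a $K_Q$-point of $F$, hence of $\mathcal A=\operatorname{Alb}(F)$. Let $S$ be its Zariski closure over the algebraically closed field $I$. Let $\mathcal A'$ be the abelian subvariety generated by $S-S$. By rigidity of abelian subvarieties, $\mathcal A'$ is defined over $L$.

Let $L'$ be the function field of the image of $F$ in $\mathcal A/\mathcal A'$. Let $H'$ consist of the forms in $H$ that vanish on $\mathcal A'$. Then $L'\subset I$ and $H'\subset\Omega_{L'/L}$.

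An invariant form vanishes on $S$ exactly when it vanishes on $\mathcal A'$. So the kernel of $I\otimes_LH\to\Omega_{K_Q/I}$ is $I\otimes_LH'$.

The $\Lambda$-derivations annihilating $H|_Q$ have field of constants $I$. Their Lie derivatives kill the forms in $H$, because those forms are closed. By (†), the kernel of $K_Q\otimes_LH\to\Omega_{K_Q/I}$ is therefore $K_Q\otimes_LH'$.

The image of this last map has dimension $\operatorname{rk}_QH-e$, which gives the formula for $\dim(H/H')$. It follows that
$$e\le\operatorname{rk}_QH'\le\operatorname{rk}_QdL'\le e.\qquad∎$$

## 7. Proof of Theorem 3.1

For a flat subspace $A\subset W$, put
$$\Theta(A)=A+\sum_{U\text{ a factor of }A}dL_U.$$
Given a finite list $B_1,\dots,B_m$ of flat subspaces, with repetitions allowed, put
$$c(A)=\#\{j:A\not\subset B_j\},\qquad \delta_Q(A)=\operatorname{rk}_Q\Theta(A)+c(A)-\dim A.$$
The list will record the dimensions lost by slicing.

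**Proposition 7.1.** *For any list, if $Q$ is admissible and $\delta_Q\ge0$ on all flat subspaces, then some limit has $\delta_{Q^0}\ge0$ on all flat subspaces.*

This implies Theorem 3.1. Take the empty list. If $\operatorname{rk}_QW=q$, then $\delta_Q\ge0$. For closed $L$, the definition of $L_U$ gives $\Theta(W_L)\subset dL$. So the limit supplied by the proposition satisfies the hypothesis of Lemma 5.4.

Call a factor $U$ *fixed* on $Q$ if $dL_U|_Q=0$, and *moving* otherwise. We first treat fixed factors, keeping the notation $L,F$ of §6.

**Lemma 7.2.** *Suppose $\delta_Q\ge0$, and let $E$ be a flat subspace all of whose factors are fixed. There are $L$-subspaces $V\subset H\subset H^0(F,\Omega^1_F)$ such that:*

1. *$H$ spans the image of $E$ in $\Omega_{K/L}$;*
2. *$\operatorname{rk}_QV=\dim V\ge\dim E-c(E)$;*
3. *every limit with $\operatorname{rk}_{Q^0}V=\dim V$ has $\delta_{Q^0}(A)\ge0$ for all flat $A\subset E$.*

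*Proof.* For $J\subset\{1,\dots,m\}$ put $E_J=E\cap\bigcap_{j\in J}B_j$. By Lemma 5.5, all these bundles are unipotent on $F$, once the model is large enough.

Fix a general $y\in F(L)$ and apply Lemma 6.1 after embedding $L$ in $\mathbb C$. We obtain $h:E_y\to H^0(F,\Omega^1_F)$ such that each $h(E_{J,y})$ spans the image of $E_J$. We may take $h$ over $L$, because the required inclusions are linear conditions over $L$ and spanning is an open condition. Put $H=h(E_y)$.

Let $\mathcal N$ be the kernel of the map $K_Q\otimes_LE_y\to\Omega_{K_Q/\Lambda}$ induced by $h$. All factors of $E_J$ are fixed, so $\Theta(E_J)|_Q=E_J|_Q$. Thus $\delta_Q(E_J)\ge0$ gives
$$\dim\big(\mathcal N\cap(K_Q\otimes E_{J,y})\big)\le c(E_J)\le m-|J|.\tag{5}$$

Choose general $L$-linear functionals $\mu_j$ on $E_y$ vanishing on $E_{\{j\},y}$. Rado's theorem [R] says that general vectors chosen from subspaces $S_1,\dots,S_m$, one from each, span a space of dimension
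$$\min_J\Big(\dim\sum_{j\in J}S_j+m-|J|\Big).$$
By (5), the restrictions of the $\mu_j$ span $\mathcal N^*$. So, for $V_y=\bigcap_j\ker\mu_j$, the space $K_Q\otimes V_y$ meets $\mathcal N$ trivially. At most $c(E)$ of the $\mu_j$ are nonzero. Hence $V=h(V_y)$ satisfies assertion 2.

For assertion 3, let $J=\{j:A\subset B_j\}$. Then $A\subset E_J$, and
$$\operatorname{rk}_{Q^0}E_J\ge\dim(V_y\cap E_{J,y})\ge\dim E_J-(m-|J|).$$
Consequently $\dim A-\operatorname{rk}_{Q^0}A\le m-|J|=c(A)$. ∎

*Proof of Proposition 7.1.* We use induction on $\dim Q$, for all lists simultaneously.

We have $\Theta(A+A')=\Theta(A)+\Theta(A')$ and $\Theta(A\cap A')\subset\Theta(A)\cap\Theta(A')$. So the rank term in $\delta$ is submodular, and the same is clearly true of $c$. Hence, on every generic subvariety,
$$\delta(A+A')+\delta(A\cap A')\le\delta(A)+\delta(A').\tag{6}$$

Call $A$ *tight* if $\delta_Q(A)=0$. If $A$ and $A'$ are tight, then equality holds in (6) for $Q$. Their sum and intersection are then tight, and
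$$\Theta(A\cap A')|_Q=\Theta(A)|_Q\cap\Theta(A')|_Q.\tag{7}$$
In particular, for each factor $U$ there is a largest tight subspace $A_U$ not having $U$ as a factor.

**Case 1: every factor of $W$ is fixed.** This includes the case $\dim Q=0$. Apply Lemma 7.2 with $E=W$, and then Lemma 6.2.

**Case 2: $dL_U|_Q\not\subset\Theta(A_U)|_Q$ for some $U$.** Choose $f\in L_U$ with $df|_Q\notin\Theta(A_U)|_Q$. Apply Lemma 3.2 to $f:X\to\mathbb P^1$, obtaining $Q'$ of dimension $\dim Q-1$.

Add to the list the largest flat subspace not having $U$ as a factor. This increases $c(A)$ by one exactly when $U$ is a factor of $A$. Write $\delta'$ for the function attached to the new list.

Passing from $Q$ to $Q'$ lowers the rank of $\Theta(A)$ by one if $df|_Q\in\Theta(A)|_Q$, and otherwise leaves it unchanged. So $\delta'_{Q'}(A)\ge0$ whenever $U$ is a factor of $A$ or $A$ is not tight. In the remaining case $A\subset A_U$, and the rank does not drop. Thus $\delta'_{Q'}\ge0$.

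By induction, some limit has $\delta'_{Q'^0}\ge0$. Let $Q^0$ be the corresponding limit of $Q$. Lemma 3.2 gives
$$\operatorname{rk}_{Q^0}\Theta(A)\ge\operatorname{rk}_{Q'^0}\Theta(A).$$
If $U$ is a factor of $A$, then $df\in\Theta(A)$, and the difference is exactly one. Hence $\delta_{Q^0}\ge\delta'_{Q'^0}\ge0$.

**Case 3: some factor moves, and $dL_U|_Q\subset\Theta(A_U)|_Q$ for every $U$.**

*Step 1: a tight subspace with only fixed factors.* Choose a tight $E$ of least dimension such that $\Theta(E)|_Q$ contains $dL_U|_Q$ for some moving $U$. Then $E\ne0$.

If $E$ had a moving factor $U'$, then (7) would give
$$dL_{U'}|_Q\subset\Theta(E)|_Q\cap\Theta(A_{U'})|_Q=\Theta(E\cap A_{U'})|_Q.$$
But $E\cap A_{U'}$ is tight and strictly smaller than $E$. So all factors of $E$ are fixed.

Take $V\subset H$ from Lemma 7.2. Since $E$ is tight,
$$V|_Q=H|_Q=E|_Q,\qquad \dim V=\dim E-c(E).\tag{8}$$

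*Step 2: choosing the slice.* The space $H|_Q$ contains $dL_U|_Q\ne0$. So Lemma 6.3 gives $L'$ and $H'$ with $e>0$. By that lemma and (8), the map $V\to H/H'$ is onto. Hence $V'=V\cap H'$ has dimension $e$, and $H=V+H'$.

Choose a surjective morphism $\pi:X\to Z$ for which $L'$ is algebraic over $k(Z)$. Take $k(Z)$ large enough that a basis of $V'$ is represented by rational forms on $Z$. Then $R=\pi(Q_X)$ has dimension $e$.

By Lemma 6.2, $V'$ has rank $e$ on some limit of $Q$. The image $R^0$ of that limit has dimension $e$, so it is a component of the special fibre of $R$.

Since the forms in $V'$ come from $Z$, *every* limit $Q^0$ mapping onto $R^0$ satisfies
$$V'|_{Q^0}=dL'|_{Q^0}\supset H'|_{Q^0}.$$
As $H=V+H'$, every such limit also satisfies
$$V|_{Q^0}=E|_{Q^0}\supset dL'|_{Q^0}.\tag{9}$$

*Step 3: induction.* Apply Lemma 3.2 to $\pi$ and $R^0$, obtaining $Q'$ of dimension $\dim Q-e$.

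Form a new list by replacing each $B_j$ not containing $E$ by $0$, and adding $e$ further copies of $0$. For $A\ne0$ we have $c'(A)\ge c(A)+e$, with equality if $A\supset E$. Slicing lowers ranks by at most $e$, so $\delta'_{Q'}\ge0$.

By induction, some limit has $\delta'_{Q'^0}\ge0$. Let $Q^0$ be the corresponding limit of $Q$. It maps onto $R^0$.

*Step 4: verification.* If $A\supset E$, then (9) and Lemma 3.2 give
$$\delta_{Q^0}(A)=\delta'_{Q'^0}(A)\ge0.$$
Taking $A=E$ and using (8) and (9), we obtain
$$\operatorname{rk}_{Q^0}V=\operatorname{rk}_{Q^0}E\ge\dim E-c(E)=\dim V.$$
So equality holds, and $\delta_{Q^0}(E)=0$. By Lemma 7.2, $\delta_{Q^0}(A)\ge0$ for all flat $A\subset E$ as well.

Finally, for an arbitrary flat $A$, inequality (6) gives
$$\delta_{Q^0}(A)\ge\delta_{Q^0}(A+E)+\delta_{Q^0}(A\cap E)-\delta_{Q^0}(E)\ge0.$$
This proves Proposition 7.1, and with it Theorems 3.1 and 1.1. ∎
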